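\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,fullpage,hyperref}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}\newcommand{\dm}{\mathrm{DM}}
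\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\EB}{EB}\DeclareMathOperator{\Bl}{Bl}\DeclareMathOperator{\Gr}{Gr}

\newtheorem{Teo}{Theorem}[section]
\newtheorem{Lemma}[Teo]{Lemma}
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Remark}[Teo]{Remark}

\begin{document}
\title{Stable maps to quotient stacks without a good moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct proper moduli stacks of maps from curves to an arbitrary quotient stack $[W/H]$, assuming only that the generic point of the curve lands in a quasi-projective Deligne--Mumford open substack. The group $H$ need not be reductive, and the target need not have a good moduli space. For smooth targets the compactification carries a virtual class. The key step embeds the target in a stack with a projective good moduli space and a proper Deligne--Mumford open substack. We also prove a quasi-projectivity theorem for stacks of maps from varieties of any dimension. As applications, we compactify moduli of fibrations over curves with arbitrary degenerate fibers, and we show that bounded families of flat Mori fiber spaces with K-stable general fiber have quasi-projective moduli.
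\end{abstract}
\maketitle

\section{Introduction}

A fibration over a curve $C$ is a map from $C$ to a moduli stack $\cX$. Its general fiber usually belongs to a well-behaved open substack $\cU\subseteq\cX$, but its special fibers can be very singular and can have non-reductive automorphism groups. To compactify moduli of fibrations, one therefore wants a proper moduli stack of maps $C\to\cX$ sending the generic point to $\cU$, with no assumption on the rest of $\cX$. Compactifications of spaces of maps are known:
\begin{enumerate}
\item when $\cX$ is a projective variety or Deligne--Mumford stack, by Kontsevich \cite{Kon} and Abramovich--Vistoli \cite{AV};
\item when $\cX=[W/G]$ with $W$ affine and $G$ reductive, and $\cU$ is a semistable locus with finite stabilizers, by quasimap theory \cite{CKM,CCK};
\item when $\cX=[W/G]$ with $W$ projective and $G$ reductive, and the curve is fixed, by the theory of gauged maps of Mundet, Schmitt and Gonz\'alez--Solis--Woodward \cite{Sch,GSW};
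\item when $\cX$ is a quotient stack with a projective good moduli space and $\cU$ is its properly stable locus, by Di Lorenzo and Inchiostro \cite{DLI}.
\end{enumerate}
These results require a good moduli space, or a stability condition coming from reductive GIT. The stack of all polarized varieties has no good moduli space, and KSBA stability differs from asymptotic GIT stability \cite{WX}. Inchiostro and Zhao recently constructed projective moduli of log Calabi--Yau fibrations over curves by birational methods. They point out \cite[\S1.3.1]{IZ} that the obstacle to using quasimaps is to find an enlargement of $\cU$ which contains the degenerate fibers and has a projective good moduli space.

We prove that such an enlargement exists for every quotient stack, and we deduce a compactification in that generality. As in \cite{DLI}, there are two parts. We first treat a class of targets containing a proper Deligne--Mumford open substack (Theorem \ref{T:target}). We then embed an arbitrary quotient stack in such a target (Theorem \ref{T:enlarge}), which gives our main result, Theorem \ref{T:main}.

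\medskip

By a \emph{quotient stack} we mean a stack $[W/H]$, where $H$ is any linear algebraic group and $W$ is a quasi-projective scheme with an $H$-linearized ample line bundle. These are exactly the stacks of finite type with affine stabilizers and the resolution property \cite{Tot,Gro}. A separated Deligne--Mumford stack of finite type is called \emph{(quasi-)projective} if its coarse space is.

\begin{Def}
A \emph{target} $(\cZ,\cV)$ consists of a quotient stack $\cB$ with a projective good moduli space $X$, a projective morphism $\rho\colon\cZ\to\cB$, and a projective Deligne--Mumford open substack $\cV\subseteq\cZ$. It is \emph{polarized} if there is a line bundle on $\cB$ whose semistable locus $\cB^{ss}$ over $X$ is Deligne--Mumford and satisfies $\cV=\rho^{-1}(\cB^{ss})$.
\end{Def}

Let $\phi\colon\cC\to\cZ$ be a morphism from a twisted $n$-marked curve of genus $g$, and let $f\colon C\to X$ be the induced map on the coarse curve. We always assume
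\[
2g-2+n\ge0\quad\text{or}\quad f\text{ is not constant.}\tag{$*$}
\]
A \emph{tail} is a connected unmarked subcurve of arithmetic genus zero which is contracted by $f$ and meets the rest of the curve in exactly one point. The \emph{core} is the union of the components which lie in no tail.

\begin{Def}\label{D:stable}
A representable morphism $\phi\colon\cC\to\cZ$ is a \emph{stable map} if
\begin{enumerate}
\item the restriction of $\rho\circ\phi$ to each tail factors through $\Spec\bC$;
\item the generic points of the core, the nodes of the core and the markings map to $\cV$;
\item the automorphism group of the marked map is finite.
\end{enumerate}
Its \emph{class} is the homomorphism $\beta\colon\Pic(\cZ)\to\bQ$, $\cL\mapsto\deg\phi^*\cL$.
\end{Def}

When $\rho$ is the identity there are no tails, and one obtains the quasimaps of \cite{DLI}. The tails play the role of the bubbles of gauged maps \cite{GSW}.

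\begin{Teo}\label{T:target}
For every target, stable maps form a separated Deligne--Mumford stack $\cK_{g,n}(\cZ,\cV)$, locally of finite type, whose irreducible components are proper. If the target is polarized, the substack $\cK_{g,n}(\cZ,\cV,\beta)$ of maps of class $\beta$ is proper. If $\cZ$ is smooth, $\cK_{g,n}(\cZ,\cV)$ has a perfect obstruction theory.
\end{Teo}

Now let $\cX$ be any quotient stack, and let $\cU\subseteq\cX$ be a quasi-projective Deligne--Mumford open substack. Fix a morphism $p\colon\cX\to X$ to a projective scheme, which may be a point. Let $\cM_{g,n}(\cX,\cU)$ be the stack of representable maps $\phi$ to $\cX$ from smooth twisted $n$-marked curves of genus $g$, sending the generic point and the markings to $\cU$, such that $2g-2+n>0$ or $p\circ\phi$ is not constant. All families of such maps factor through the scheme-theoretic closure of $\cU$, so we assume that $\cU$ is schematically dense.

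We call $\cU$ \emph{Mumford stable} in $\cX$ if there are sections $s_1,\dots,s_r$ of a line bundle on $\cX$ whose non-vanishing loci $\cX_{s_i}$ have union $\cU$ and have affine coarse spaces.

\begin{Teo}\label{T:main}
There is a target $(\cZ,\cV)$ with an open embedding $\cX\subseteq\cZ$ such that $\cU\subseteq\cV$ and $\cM_{g,n}(\cX,\cU)$ is open in $\cK_{g,n}(\cZ,\cV)$. Moreover:
\begin{enumerate}
\item The closure of every finite type substack of $\cM_{g,n}(\cX,\cU)$ is a proper Deligne--Mumford stack.
\item If $\cU$ is Mumford stable, the target can be chosen polarized. The maps of a given class $\beta$ then form an open substack of the proper stack $\cK_{g,n}(\cZ,\cV,\beta)$.
\item If $\cX$ is smooth, then $\cU$ is always Mumford stable, and the target can be chosen polarized and smooth. In particular $\cK_{g,n}(\cZ,\cV,\beta)$ has a virtual fundamental class.
\end{enumerate}
\end{Teo}

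For instance, part (3) provides a quasimap theory for quotients of smooth varieties by non-reductive groups. For sources of any dimension we prove the following.

\begin{Teo}\label{T:qp}
Let $Y\to\cS$ be a flat projective morphism with geometrically integral fibers of positive dimension, over a quasi-projective Deligne--Mumford stack. Assume that $\cU$ is Mumford stable in $\cX$. Then the stack $\Hom_\cS(Y,\cX;\cU)$ of maps from fibers of $Y$ to $\cX$ which send the generic point to $\cU$ is separated and Deligne--Mumford. Each of its open substacks of finite type is quasi-projective.
\end{Teo}

The boundary of our compactification generally involves points outside $\cX$. We do not claim that the compactification is projective, or independent of the choice of $\cZ$.

\subsection{Applications}
Let $\Hilb$ be the Hilbert scheme of $\bP^N$ for a fixed Hilbert polynomial. Let $\cU\subseteq[\Hilb/\PGL_{N+1}]$ be a locally closed quasi-projective Deligne--Mumford substack, and let $\overline\cX$ be its scheme-theoretic closure. A \emph{fibration} over a base is a map from it to $\overline\cX$. Thus it is a $\bP^N$-bundle together with a flat family of subschemes which are limits of objects of $\cU$.

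\subsubsection{Fibrations with arbitrary degenerate fibers}
\begin{Teo}\label{T:fib}
Assume that $2g-2+n>0$.
\begin{enumerate}
\item Suppose that $\cU$ is proper. Consider fibrations over twisted $n$-marked curves of genus $g$ with finite automorphism group, such that the $\bP^N$-bundle is trivial on the tails, and the fibers over the generic points, nodes and markings of the core lie in $\cU$. They form a separated Deligne--Mumford stack with proper irreducible components.
\item In general, every finite type open substack of $\cM_{g,n}(\overline\cX,\cU)$ is dense and open in a proper Deligne--Mumford stack of stable maps, over which the universal fibration extends to a flat fibration over twisted curves.
\end{enumerate}
\end{Teo}

Part (1) involves no enlargement. It applies to $\overline\cM_h$ and to the connected components of KSBA moduli, with their pluricanonical embeddings. For $\overline\cM_h$ it extends the moduli of fibered surfaces of \cite{AVf} to surfaces with non-nodal fibers. Part (2) applies also to K-stable Fano varieties, and to polarized abelian varieties and Calabi--Yau manifolds \cite{Vie}.

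\subsubsection{Moduli of Mori fiber spaces}
Let $\cU$ be a connected component of the moduli stack of K-stable Fano varieties, or of normal KSBA-stable varieties. Embed it in $[\Hilb/\PGL_{N+1}]$ using $-mK$, respectively $mK$, with $m$ sufficiently divisible. Let $\cX\subseteq\overline\cX$ be the open locus of schemes without embedded points.

\begin{Teo}\label{T:mori}
For $Y\to\cS$ as in Theorem \ref{T:qp}, the stack of fibrations $\Hom_\cS(Y,\cX;\cU)$ is separated and Deligne--Mumford, and its open substacks of finite type are quasi-projective. Over smooth marked curves with $2g-2+n>0$, the fibrations of a fixed class form a stack of finite type.
\end{Teo}

Every flat Mori fiber space with klt total space and K-stable general fiber is a point of such a stack for a suitable $m$, because its fibers are Cohen--Macaulay. The base can be a fixed variety, or can vary among curves or canonically polarized manifolds. Quasi-projectivity of moduli is known for good minimal models with canonical singularities \cite{Vie}, and up to normalization for klt good minimal models and some Calabi--Yau fibrations \cite{Jia,HH}. For uniruled varieties it fails in general \cite{Kol06}.

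\subsection{Enlargements of quotient stacks}
Theorem \ref{T:main} rests on the following statement.

\begin{Teo}\label{T:enlarge}
Let $\cX$ be a quotient stack with a morphism to a projective scheme $X$, and let $\cU\subseteq\cX$ be a schematically dense quasi-projective Deligne--Mumford open substack. There is an open embedding $\cX\subseteq\cB$ over $X$, with schematically dense image, such that:
\begin{enumerate}
\item $\cB$ is a quotient stack whose good moduli space is a closed subscheme of $X$;
\item $\cU$ is contained in a projective Deligne--Mumford open substack $\cB_\dm\subseteq\cB$;
\item if $\cU$ is Mumford stable, then $\cB_\dm$ is the semistable locus over $X$ of a line bundle.
\end{enumerate}
\end{Teo}

Conversely, (1) and (2) force $\cX$ to be a quotient stack and $\cU$ to be quasi-projective. The proof combines a cone construction, in the spirit of the reductive envelopes of Doran--Kirwan \cite{DK}, with the extended blow-ups of \cite{DLI} and the reduction of stabilizers of Kirwan and Edidin--Rydh \cite{ER}.

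\subsection{Organization of the paper}
Section \ref{S:prelim} recalls the results that we use and constructs the cones. Theorem \ref{T:target} is proved in Section \ref{S:stable}, Theorems \ref{T:enlarge} and \ref{T:main} in Section \ref{S:enlarge}, and Theorem \ref{T:qp} in Section \ref{S:qp}. Section \ref{S:app} treats fibrations.

\subsection{Conventions}
We work over $\bC$. Twisted curves are balanced, and $\Sigma$ denotes their markings. The coarse space of a Deligne--Mumford stack is denoted by the corresponding roman letter. A projective morphism is representable and proper, with a relatively ample line bundle. Closures are scheme-theoretic.

\section{Quotient stacks and cones}\label{S:prelim}

The new tool in this section is Lemma \ref{L:cone}. It is used both to enlarge targets and to produce limits of stable maps.

\subsection{Twisted maps and quasimaps}
Every quotient stack can be written as $[W/\GL_N]$ with $W$ quasi-affine. To see this, induce from $H$ to a general linear group, pass to the $\Gm$-torsor of a linearized ample line bundle, and induce once more. In particular its diagonal is affine. If it has a good moduli space $X$, then $W\to X$ is affine. The \emph{semistable locus} of a line bundle $\cL$ is then the union of the non-vanishing loci of sections of positive powers of $\cL$, defined locally on $X$. It has a good moduli space projective over $X$ \cite{Alp}. If it is Deligne--Mumford and $X$ is projective, it is a projective Deligne--Mumford stack.

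\begin{Teo}[{\cite[Theorem 1.4.1, \S9, Lemma 2.4.1]{AV}}]\label{T:AV}
Let $\cP$ be a proper Deligne--Mumford stack over a noetherian scheme $T$, with coarse space $P$ projective over $T$.
\begin{enumerate}[\rm(a)]
\item Twisted stable maps to $\cP$ of fixed genus, degree and number of markings form a proper Deligne--Mumford stack over $T$.
\item A morphism to $\cP$ from a family of twisted curves, not constant on any fiber, factors through a twisted stable map. Its coarse map is the usual stabilization of the map to $P$.
\item Let $y$ be a closed point of a regular two-dimensional scheme $N$. A morphism $N\sm\{y\}\to\cP$ extends to $N$ if its composition with $\cP\to P$ does.
\end{enumerate}
\end{Teo}

\begin{Teo}[{\cite[Theorem 3.25, Lemma 3.23]{DLI}}]\label{T:DLI}
Let $\cY$ be a quotient stack with a projective good moduli space $X$, let $L$ be ample on $X$, and let $\cV$ be the semistable locus of a line bundle. Assume that $\cV$ is Deligne--Mumford. Consider representable maps from twisted curves to $\cY$ which send generic points, nodes and markings to $\cV$. Require that $\omega_C(\Sigma)\otimes f^*L^3$ be nef, and that no component on which it has degree zero be mapped to a single point of $\cV$. For fixed $g$, $n$ and $\beta$, these stable quasimaps form a proper Deligne--Mumford stack.
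\end{Teo}

\subsection{Cones}
\begin{Lemma}\label{L:affine}
Let $\cW$ be a separated Deligne--Mumford stack with affine coarse space. Every representable morphism from $\cW$ to a stack $\cB$ with affine diagonal is affine.
\end{Lemma}
\begin{proof}
If $T\to\cB$ is a morphism from an affine scheme, then $T\times_\cB\cW$ is an algebraic space affine over $\cW$. Its quasi-coherent sheaves have no higher cohomology, so it is affine by Serre's criterion.
\end{proof}

\begin{Lemma}\label{L:cone}
Let $\cB$ be a quotient stack with good moduli space $X$. Let $j\colon\cW\to\cB$ be representable and of finite type, let $\cH$ be a $j$-ample line bundle, and let $s_1,\dots,s_r$ be sections of $\cH$ such that each $\cW_{s_i}\to\cB$ is affine. Then $\cW$ is a schematically dense open substack, over $\cB$, of a quotient stack $\cY\to\cB$ such that:
\begin{enumerate}
\item the good moduli space of $\cY$ is a closed subscheme of $X$;
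\item after passing to powers, $\cH$ extends to a line bundle $\cO_\cY(1)$, the $s_i$ extend, and $\cY_{s_i}=\cW_{s_i}$;
\item the semistable locus $\cY^{ss}$ of $\cO_\cY(1)$ is representable over $\cB$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The $\cO_\cB$-algebra $j_*\cO_{\cW_{s_i}}$ is of finite type, and it is the colimit of the sheaves $j_*\cH^m$ under multiplication by $s_i$. Replace $\cH$ and the $s_i$ by suitable powers. A large enough coherent subsheaf $\cF\subseteq j_*\cH$ then contains the $s_i$, defines an immersion $\cW\to\bP(\cF)$, and is such that $\cF/s_i$ generates $j_*\cO_{\cW_{s_i}}$ for every $i$. Set
\[
\cR=\operatorname{im}\Big(\Sym\cF\to\bigoplus_{m\ge0}j_*\cH^m\Big),\qquad \cY=[\Spec_\cB\cR/\Gm].
\]
Then $\Proj_\cB\cR$ is open in $\cY$ and is the closure of $\cW$ in $\bP(\cF)$. The open substack $\cW$ is schematically dense in $\cY$, because $\cR$ injects into the functions on the $\Gm$-torsor of $\cH$.

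The stack $\cY$ is affine over $\cB\times B\Gm$ and $\cR_0$ is a quotient of $\cO_\cB$, which gives (1). We have $\cR[s_i^{-1}]_0=j_*\cO_{\cW_{s_i}}$, which gives (2). Sections of positive degree vanish on the vertex of the cone, so $\cY^{ss}\subseteq\Proj_\cB\cR$. This gives (3).
\end{proof}

\begin{Cor}\label{C:cone}
Suppose that $X$ is projective, and let $\cV\to\cB$ be a representable morphism from a projective Deligne--Mumford stack. There is a cone $\cY\to\cB$ as above with $\cV=\cY^{ss}$.
\end{Cor}
\begin{proof}
Pull back an ample line bundle from $V$, with sections such that the $V_{s_i}$ are affine and cover $V$. By Lemma \ref{L:affine} we may apply Lemma \ref{L:cone}. Then $\cV=\bigcup\cY_{s_i}$ is the preimage of a dense open subset of the good moduli space of $\cY^{ss}$. This open subset is $V$, which is proper, so it is everything.
\end{proof}

\subsection{Mumford stable open substacks}
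The first criterion is Mumford's converse to GIT \cite[Converse 1.13]{MFK}, in the form that we need.

\begin{Lemma}\label{L:smooth}
Every dense quasi-projective Deligne--Mumford open substack $\cU$ of a smooth quotient stack $\cX$ is Mumford stable.
\end{Lemma}
\begin{proof}
Take sections $s_i$ of an ample line bundle on $U$ such that the $U_{s_i}$ form an affine cover. Extend the pullback of this bundle to $\cX$. After twisting by a large multiple of the divisorial part $D$ of $\cX\sm\cU$, the $s_i$ extend and vanish along $D$. The open embedding $\cU_{s_i}\subseteq\cX_{s_i}$ is affine by Lemma \ref{L:affine}, and its complement has codimension at least two. Hence it is an equality.
\end{proof}

\begin{Lemma}\label{L:extend}
Let $\cU$ be a schematically dense open substack of a quotient stack $\cX$, let $\cL$ be a line bundle on $\cX$, and let $s\in H^0(\cU,\cL)$. Suppose that for every map from a smooth pointed curve $(T,0)$ to $\cX$ under which the preimage of $\cU$ is $T\sm\{0\}$, the pullback of $s$ has a zero at $0$. Then a power of $s$ extends to a section on $\cX$ which vanishes on $\cX\sm\cU$.
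\end{Lemma}
\begin{proof}
Extensions are unique, so we may work on an affine chart $\Spec A$ where $\cL$ is trivial. Let $I$ define the complement of $\cU$. By hypothesis, the closure of the graph of $s$ in $\Spec A\times\bP^1$ meets $V(I)\times\bP^1$ only in $V(I)\times\{0\}$. So $A'=A[s]$ is finite over $A$, and $s\in\sqrt{IA'}$. Since $A'/A$ is supported on $V(I)$, we have $I^bA'\subseteq A$ for some $b$. Thus $s^a\in I^{b+1}A'\subseteq I$ for $a\gg0$.
\end{proof}

\section{Stable maps and their moduli}\label{S:stable}

In this section we prove Theorem \ref{T:target}. Since $\cV$ need not be a semistable locus, there may be no line bundle on $\cZ$ which measures the base points of a map. We get around this by lifting the core of the map to a cone in which $\cV$ is a semistable locus. We fix a target and an ample line bundle $L$ on $X$, and write $\cK=\cK_{g,n}(\cZ,\cV)$.

\subsection{The stack of stable maps}
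If two tails meet and neither contains the other, then their union is the whole curve, which $(*)$ forbids. So the maximal tails are disjoint. The core $C^\circ$ is an $n$-marked nodal curve of genus $g$, and it is the unique contraction of tails on which $\omega(\Sigma)\otimes f^*L^3$ is nef.

In a family, the cores form a family of marked curves with a contraction $c\colon C\to C^\circ$. Indeed, \'etale locally near a point of the base, add three sections through each component of the core of that fiber and stabilize. On nearby fibers only tails are contracted and nefness persists. Hence these local contractions give the cores, and they glue.

We call a representable map \emph{prestable} if it satisfies (1) and (2) of Definition \ref{D:stable}. Its \emph{base locus} $B\subseteq C^\circ$ is the image of the tails and of $\phi^{-1}(\cZ\sm\cV)$.

\begin{Lemma}\label{L:open}
Prestability is an open condition. For a prestable family, $c$ lifts to a map of twisted curves $c\colon\cC\to\cC^\circ$, and $\rho\circ\phi=\psi\circ c$ for a representable map $\psi\colon\cC^\circ\to\cB$. The base locus is closed, finite over the base, and disjoint from the nodes and markings of $C^\circ$.
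\end{Lemma}
\begin{proof}
Representability is open because the relative inertia of $\phi$ is finite and unramified over $\cC$. Write $\cB=[W/\GL_N]$. Then $\rho\circ\phi$ consists of a vector bundle $E$ and a section of the associated bundle with fiber $W$.

Suppose that the fiber over a point $t$ is prestable. Its tails have no stacky points, since $\rho\circ\phi$ is representable and constant on them, and $E$ is trivial on them. The fibers of $c$ are trees of rational curves. So near $t$ the tails have no stacky points, $c_*E$ is locally free, and $E=c^*c_*E$. As $c_*\cO=\cO$, the map $f$ descends to the core. The section descends too, because $W\to X$ is affine. This constructs $\psi$ and shows that (1) is open. Condition (2) says that the closed set $B$ has finite fiber and misses the nodes and markings, so it is open as well.
\end{proof}

A prestable map thus induces a representable map
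\[
u\colon\cC\longrightarrow\cP:=\cC^\circ\times_\cB\cZ .
\]
We call a component $D$ of the core \emph{trivial} if it is disjoint from $B$, it is contracted in $V$, and $\omega_{C^\circ}(\Sigma)$ has degree zero on $D$.

\begin{Lemma}\label{L:stab}
A prestable map is stable if and only if $u$ is a twisted stable map and no component is trivial.
\end{Lemma}
\begin{proof}
An unstable component of $u$, or a trivial component, carries a nonzero vector field vanishing at its special points. On such a component $\phi$ factors through a point or through the classifying stack of a finite group. So this vector field is an infinitesimal automorphism of $\phi$.

Conversely, suppose that there are no such components. Automorphisms of $\phi$ act on $C^\circ$, preserving $\Sigma$, $B$ and the rational map to $V$. A component contracted in $V$ is contracted in $X$. Hence $\omega_{C^\circ}(\Sigma)$ is nonnegative on it, and $\omega_{C^\circ}(\Sigma+B)$ is positive on it. So the action on $C^\circ$, and therefore on $\cC^\circ$, is through a finite group. An automorphism acting trivially on $\cC^\circ$ induces an automorphism of $\psi$. The latter is determined at the generic points, where it comes from the finite stabilizers of $\cV$. Finally, the automorphisms acting trivially on $\psi$ are automorphisms of $u$.
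\end{proof}

Maps from twisted curves to $\cZ$ form an algebraic stack, locally of finite type and with separated quasi-compact diagonal \cite{Ols,HR}. By Lemma \ref{L:open} and the semicontinuity of the dimension of stabilizers, $\cK$ is an open Deligne--Mumford substack of it. If $\rho$ is the identity, Lemma \ref{L:stab} shows that stable maps have no tails. If moreover the target is polarized, they are the stable quasimaps of Theorem \ref{T:DLI}.

\subsection{Separatedness}
Let $R$ be a complete discrete valuation ring with algebraically closed residue field and fraction field $K$. We use the following standard fact.

\smallskip
\noindent(N) \emph{Let $h\colon C'\to C$ be a morphism of marked nodal curves over $R$ which is an isomorphism over $K$. Then $h$ is an isomorphism outside finitely many points of $C$, whose preimages are trees of rational curves. Such a tree has one external point if it lies over a smooth unmarked point, and two otherwise.}
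\smallskip

\noindent Here an external point is a marking or a point where the tree meets the rest of the fiber.

\begin{Lemma}\label{L:hartogs}
Let $\cC_1,\cC_2$ be open substacks of twisted curves over $R$ with the same coarse space $C$, and let $\psi_i\colon\cC_i\to\cB$ be representable. An isomorphism $(\cC_1,\psi_1)\cong(\cC_2,\psi_2)$ over the complement of finitely many closed points of the special fiber of $C$ extends over $C$.
\end{Lemma}
\begin{proof}
By Lemma \ref{L:affine}, $\cC_i$ is the spectrum of a quasi-coherent algebra on $C\times\cB$. Since $\cC_i$ is $S_2$, this algebra is the pushforward of its restriction to the complement of the given points.
\end{proof}

\begin{Lemma}\label{L:hidden}
Let $\phi$ be a stable map over $R$, and let $y$ be a smooth unmarked closed point of the special fiber of $C^\circ$. Suppose that $y$ has a neighborhood $N$ with $B\cap N\subseteq\{y\}$, such that $N\sm\{y\}\to V$ extends to $N$. Then $y\notin B$.
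\end{Lemma}
\begin{proof}
Shrink $N$ so that it is regular. Theorem \ref{T:AV}(c) gives an extension $\phi'\colon N\to\cV$, and $\rho\circ\phi'\cong\psi$ by Lemma \ref{L:hartogs}. So $\phi'$ defines a section of $\cP$ over $N$. Over $N$ the map $u$ factors through this section, since it does so on the generic fiber. Thus $u$ contracts any tail over $y$. By stability there is none, and $\phi(y)=\phi'(y)\in\cV$.
\end{proof}

\begin{Prop}\label{P:sep}
The stack $\cK$ is separated.
\end{Prop}
\begin{proof}
Let $\phi_1,\phi_2$ be stable maps over $R$ with an isomorphism over $K$. After extending $R$, let $(h_1,h_2)\colon C'\to C_1^\circ\times_RC_2^\circ$ be the stable limit of the diagonal map from the marked curve $C^\circ_K$.

\textbf{Step 1.} \emph{The $h_i$ are isomorphisms over smooth unmarked points, and contract only components with two special points.} Otherwise, by (N), one of them, say $h_1$, contracts a rational component $D$ with a single special point. By stability of $C'$, the image $h_2(D)$ is a component of $C_2^\circ$. It has at most one special point and is contracted in $X$. This is impossible in a core.

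\textbf{Step 2.} \emph{The $h_i$ are isomorphisms.} Suppose that $h_1$ contracts a component $D$. Its image is a node or a marking, so it is not in $B_1$. Hence $D$ has a neighborhood in $C'$ which contains no base point of the generic fiber, and on which the map to $V$ is regular and contracts $D$.

Again $h_2(D)$ is a component of $C_2^\circ$, and by Step 1 the bundle $\omega(\Sigma)$ has degree zero on it. Since $h_2$ is an isomorphism over its smooth unmarked points, Lemma \ref{L:hidden} shows that it is disjoint from $B_2$. So it is trivial, contradicting Lemma \ref{L:stab}. The same argument applies to $h_2$.

\textbf{Step 3.} We now have $C_1^\circ=C_2^\circ$. Since $\cV$ is separated, the given isomorphism extends over the generic points of the special fiber of the core. By Lemma \ref{L:hartogs} it induces an isomorphism $(\cC_1^\circ,\psi_1)\cong(\cC_2^\circ,\psi_2)$. Then $u_1$ and $u_2$ are twisted stable maps to the same stack $\cP$, and we conclude by Theorem \ref{T:AV}(a).
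\end{proof}

\subsection{Properness}
\begin{Lemma}\label{L:contract}
Let $\phi$ be a prestable family over a scheme $T$ of finite type, such that $u$ is stable. Let $t\in T$ be a closed point such that not all components of $C_t$ are trivial. Over an \'etale neighborhood of $t$, the map $\phi$ factors through a family of stable maps $\cC^{st}\to\cZ$, and $\cC\to\cC^{st}$ is an isomorphism on the fibers which were already stable.
\end{Lemma}
\begin{proof}
The trivial components of $C_t$ form disjoint chains of rational curves. \'Etale locally, add three general sections through every other component of $C_t$, and let $h\colon C\to\overline C$ be the stabilization. On $C_t$ it contracts exactly these chains. Their images lie in the open set $N=\overline C\sm h(c^{-1}B)$, over which $\phi$ lands in $\cV$. After shrinking $T$, every nontrivial fiber of $h$ lies over $N$, misses the new sections and, by rigidity, is contracted in $V$.

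Form $\overline\cC$ from $\cC$ by replacing $\cC|_N$ with the Stein factorization of the proper map $\cC|_N\to N\times\cV$. Where $h$ is an isomorphism this map is finite, so nothing changes there. Thus $\overline\cC$ is a proper Deligne--Mumford stack over $T$ with coarse space $\overline C$, and $\phi$ factors through a representable map $\overline\cC\to\cZ$.

By Theorem \ref{T:AV}(b), the map $\cC\to\overline\cC$ factors through a twisted stable map $\cC^{st}\to\overline\cC$ with coarse curve $\overline C$. The map $\cC^{st}\to\cZ$ is stable at $t$ by Lemma \ref{L:stab}, hence near $t$. Finally, each nontrivial fiber of $h$ is a rational tree with at most two external points. It therefore contains a trivial component, and cannot occur in a stable fiber.
\end{proof}

\begin{Prop}\label{P:proper}
The closure of every point of $\cK$ is proper.
\end{Prop}
\begin{proof}
Represent the point by a stable map $\phi_K$ over a finitely generated field $K$. We will extend it to a family of stable maps over a proper variety $T$ whose function field is finite over $K$. By Proposition \ref{P:sep}, the image of $T$ is then closed and proper, as required.

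\textbf{Step 1.} \emph{We lift the core to a cone.} Apply Corollary \ref{C:cone} to $\rho|_\cV$. We obtain $\cY=[\Spec_\cB\cR/\Gm]$ with $\cY^{ss}=\cV$, where $\cR$ is generated by $\cF$. Away from the finite set $B$, the map $\phi_K$ gives a homomorphism $\psi^*\cF\to\phi_K^*\cH$. Extend $\phi_K^*\cH$ to a line bundle $\cN$ on $\cC_K^\circ$, allowing poles of high order along $B$. Then this homomorphism extends to $\psi^*\cF\to\cN$ and vanishes on $B$. It induces a map of algebras $\psi^*\cR\to\bigoplus\cN^m$, because the relations of $\cR$ hold on a dense open subset of the reduced curve $\cC_K^\circ$.

We have lifted $\psi$ to a map $\cC_K^\circ\to\cY$ which agrees with $\phi_K$ outside $B$ and sends $B$ to the vertex. It has the same base locus as $\phi_K$, so it has no trivial component. Hence it is a stable quasimap.

By Theorem \ref{T:DLI}, after a finite extension of $K$ it extends to a family of stable quasimaps $\cC'\to\cY$ over a proper variety $T$ with function field $K$. Let $B'$ be its base locus. The projection $\cP=\cC'\times_\cB\cZ\to\cC'$ has a section $\sigma$ over $\cC'\sm B'$, given by the map $\cC'\sm B'\to\cV\subseteq\cZ$.

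\textbf{Step 2.} \emph{We restore the tails.} By Theorem \ref{T:AV}(a), after replacing $T$ with a normal proper generically finite cover, $u_K$ extends to a twisted stable map $u\colon\cC\to\cP$. Outside $B'$ it factors through $\sigma$, since it does so over $K$.

We claim that $\cC\to\cC'$ is an isomorphism outside $B'$. This can be checked on fibers, so we may pull back to a discrete valuation ring dominating a point of $T$. A nontrivial fiber of $C\to C'$ outside $B'$ would be a rational tree with at most two external points, contracted by $u$. This contradicts the stability of $u$. So there $\cC\to\cC'$ is finite and is an isomorphism in codimension one. The claim follows since both curves are $S_2$.

By (N), the nontrivial fibers over $B'$ are tails. Thus $\cC\to\cZ$ is a prestable family with core $\cC'$, and $u$ is stable.

\textbf{Step 3.} \emph{We stabilize.} No fiber consists only of trivial components. Otherwise the base locus would be empty nearby, and both $\omega(\Sigma)$ and an ample bundle on $V$ would have degree zero. All components of the generic fiber would then be trivial.

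By Lemma \ref{L:contract}, the map $\Spec K\to\cK$ therefore extends \'etale locally on $T$. Two maps from a normal scheme to a separated Deligne--Mumford stack which are generically isomorphic are isomorphic, by a unique extension of the given isomorphism. So the local extensions glue to a map $T\to\cK$.
\end{proof}

\subsection{Proof of Theorem \ref{T:target}}
The first assertion follows from Propositions \ref{P:sep} and \ref{P:proper}.

Suppose that the target is polarized by a line bundle $\cL$ on $\cB$. The substack of maps of class $\beta$ is open and closed, so it is enough to show that it is quasi-compact. Let $\phi$ be such a map. Then $\psi$ is a prestable map without tails to the target $(\cB,\cB^{ss})$. If all components are trivial for $\psi$, then $\phi$ is a twisted stable map to $\cV$ of fixed degree, and these are bounded.

Otherwise, by Lemma \ref{L:contract}, $\psi$ factors through a stable quasimap $\cC^{st}\to\cB$ of class $\rho_*\beta$. By Theorem \ref{T:DLI} these form a stack $\cQ$ of finite type. The map $\cC\to\cC^{st}\times_\cB\cZ$ has finitely many automorphisms, so it is a twisted stable map. The universal $\cC^{st}\times_\cB\cZ$ has an ample line bundle over $\cQ$ which is a product of powers of $\omega(\Sigma)$, $L$, $\cL$ and a $\rho$-ample bundle. Its degree on $\cC$ depends only on $g$, $n$ and $\beta$. Boundedness now follows from Theorem \ref{T:AV}(a).

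Finally, suppose that $\cZ$ is smooth, so that its tangent complex $\mathbb T_\cZ$ is perfect of amplitude $[-1,0]$. Let $\pi\colon\cC\to\cK$ be the universal curve. Since $\cK$ is open in the stack of all maps, it has the obstruction theory $(R\pi_*\phi^*\mathbb T_\cZ)^\vee$ relative to the smooth stack of twisted curves \cite{Web}. On each geometric fiber, $\mathbb H^i(\cC,\phi^*\mathbb T_\cZ)$ vanishes for $i\notin\{-1,0,1\}$. For $i=-1$ it is the Lie algebra of the automorphisms of $\phi$ which fix $\cC$, and this is zero by stability. Hence the obstruction theory is perfect. \qed

\section{Enlargements of quotient stacks}\label{S:enlarge}

We now embed a quotient stack in a target. A cone gives it a projective good moduli space, and extended blow-ups then attach a compactification of $\cU$ without removing any point.

\subsection{Extended blow-ups}
Let $\cY$ be a quotient stack with good moduli space $X$, and let $\cI$ be an ideal sheaf. The \emph{extended blow-up} of \cite[Definition 5.5]{DLI} is
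\[
\EB_\cI\cY=\Big[\Spec_\cY\bigoplus_{m\in\mathbb Z}\cI^m\Big/\Gm\Big],\qquad \cI^m=\cO_\cY\text{ for }m\le0.
\]
It is a quotient stack with good moduli space $X$. It contains both $\cY$ and $\Bl_\cI\cY$ as open substacks, glued along $\cY\sm V(\cI)$, and $\cY$ is schematically dense in it. Suppose that $\cY^{ss}$ is the semistable locus of a line bundle. Then the saturated blow-up of $\cY^{ss}$ along $\cI$, which is an open substack of $\Bl_\cI\cY^{ss}$ defined in \cite{ER}, is the semistable locus over $X$ of a line bundle on $\EB_\cI\cY$ \cite[Lemma 5.10 and Proposition 2.10]{DLI}.

\begin{Prop}\label{P:kirwan}
Suppose that $X$ is projective. Let $s_i$ be sections of a line bundle on $\cY$ such that $\cU=\bigcup\cY_{s_i}$ is Deligne--Mumford and schematically dense. There is a composition of extended blow-ups $\cY^+\to\cY$, with centers disjoint from $\cU$, and a line bundle on $\cY^+$ whose semistable locus is Deligne--Mumford, contains $\cU$, and is representable over $\cY^{ss}$.
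\end{Prop}
\begin{proof}
The dense open substack $\cU\subseteq\cY^{ss}$ is the preimage of an open subset of the good moduli space, so its points are properly stable. By \cite[Theorem 2.11]{ER} there are saturated blow-ups $\cY_k\to\dots\to\cY_0=\cY^{ss}$, with centers disjoint from $\cU$, such that $\cY_k$ is Deligne--Mumford.

We argue as in the proof of \cite[Theorem 1.7]{DLI}. Set $\cY_0^+=\cY$, and suppose that $\cY_i$ is a semistable locus in $\cY_i^+$. Let $\cY_{i+1}^+$ be the extended blow-up of $\cY_i^+$ along the closure of the next center. By the property just recalled, $\cY_{i+1}$ is a semistable locus in $\cY_{i+1}^+$. Take $\cY^+=\cY_k^+$.
\end{proof}

\subsection{Proof of Theorem \ref{T:enlarge}}
Write $\cX=[W/G]$ with $W$ quasi-affine and $G$ reductive. The morphism $\cX\to X\times BG$ is quasi-affine, so every line bundle on $\cX$ is ample relative to it.

\textbf{Step 1.} \emph{The Mumford stable case.} Let $s_i$ be sections which exhibit $\cU$ as Mumford stable. By Lemma \ref{L:affine} we may apply Lemma \ref{L:cone} to $\cX\to X\times BG$ and these sections. We get $\cX\subseteq\cY$ with $\cU=\bigcup\cY_{s_i}$. The stack $\cB=\cY^+$ of Proposition \ref{P:kirwan} has the required properties.

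\textbf{Step 2.} \emph{In general, we first compactify $\cX$ and $\cU$ separately.} Lemma \ref{L:cone} for the trivial line bundle gives a schematically dense open embedding $\cX\subseteq\cB_0$, where the good moduli space of $\cB_0$ is closed in $X$.

Next apply Lemma \ref{L:cone} to the inclusion $\iota\colon\cU\to\cB_0$, using an ample line bundle on $U$ and sections defining an affine cover of $U$. Proposition \ref{P:kirwan} applies to the resulting cone. It gives a projective Deligne--Mumford stack $\cV_1$ in which $\cU$ is open and schematically dense, and a representable map $\cV_1\to\cB_0$ extending $\iota$. By Lemma \ref{L:affine}, an ample bundle on $V_1$ is ample relative to $\cB_0$. So $\cV_1$ is locally closed in $\bP(\cF)$ for some coherent sheaf $\cF$ on $\cB_0$.

\textbf{Step 3.} \emph{We glue the two.} Let $\cG$ be the image of $\cF$ in $\iota_*(\cO(1)|_\cU)$, and let $\cI$ be its first Fitting ideal. Since $\cG$ is invertible on $\cU$, the locus $V(\cI)$ misses $\cU$. Outside $V(\cI)$ the sheaf $\cG$ is locally cyclic, hence invertible because $\cU$ is schematically dense. Its strict transform on $\Bl_\cI\cB_0$ is therefore invertible \cite[Tag 0CZQ]{Sta}.

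This defines a projective morphism $\Bl_\cI\cB_0\to\bP(\cF)$. It factors through the closure of $\cU$, in which $\cV_1$ is open. So the preimage $\cB_\dm$ of $\cV_1$ is open in $\Bl_\cI\cB_0$. It contains $\cU$, and it is a projective Deligne--Mumford stack because it is projective over $\cV_1$. The stack $\cB=\EB_\cI\cB_0$ contains both $\cX$ and $\cB_\dm$, as required. \qed

\begin{Remark}\label{R:BG}
The proof shows that the map $\cX\to BG$ extends to $\cB$. If $X$ is already a good moduli space of $\cX$, one can skip the first cone, and then $\cB$ retracts onto $\cX$ as in \cite{DLI}.
\end{Remark}

\subsection{Proof of Theorem \ref{T:main}}
Take $\cB$ from Theorem \ref{T:enlarge}. For (1) and (2) set $(\cZ,\cV)=(\cB,\cB_\dm)$.

For (3), Lemma \ref{L:smooth} lets us assume that $\cB_\dm$ is a semistable locus. The stack $\cB$ is reduced, because $\cX$ is schematically dense in it. Functorial resolution of singularities gives a projective morphism $\rho\colon\cZ\to\cB$ from a smooth stack which is an isomorphism over $\cX$. Set $\cV=\rho^{-1}(\cB_\dm)$.

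In each case, $\cM_{g,n}(\cX,\cU)$ consists of stable maps by Lemma \ref{L:stab}, and it is defined among them by open conditions. Now apply Theorem \ref{T:target}, and \cite{BF} for the virtual class. \qed

\begin{Remark}
We need tails in part (3), because a smooth quotient stack need not be open in any smooth stack with a good moduli space. There are uncountably many isomorphism classes of complex unipotent groups, so one of them, $H$, is not defined over $\overline\bQ$. Let $\cX=[N/H]$ for a generically free representation $N$.

Suppose that a smooth enlargement exists. The \'etale slice theorem \cite{AHR} gives a representation of a reductive group, and a vector $v$ with stabilizer $H$, such that all stabilizers near $v$ are isomorphic to subgroups of $H$. This representation is defined over $\overline\bQ$, and so is the closed locus where stabilizers have dimension at least $\dim H$. A $\overline\bQ$-point of that locus near $v$ has stabilizer isomorphic to $H$, a contradiction.
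\end{Remark}

\section{Quasi-projectivity of stacks of maps}\label{S:qp}

We prove Theorem \ref{T:qp}. The idea, borrowed from the Krichever map \cite{SW}, is to recover a vector bundle from the jets of its global sections. We take these jets at points which map to $\cU$, so that they are parametrized by a Grassmannian over a Deligne--Mumford stack.

\begin{proof}[Proof of Theorem \ref{T:qp}]
\textbf{Step 1.} \emph{Separatedness.} The stack is algebraic and locally of finite type by \cite{HR}. An automorphism of a map from an integral variety is determined at the generic point, so the stack is Deligne--Mumford.

Consider two families over a discrete valuation ring $R$ which are generically isomorphic. Since $\cS$ is separated, they have the same source $Y_R$. Their scheme of isomorphisms is affine over $Y_R$. The given section of it extends over the generic point of the special fiber, because $\cU$ is separated. At the remaining points $Y_R$ has depth at least two, since its special fiber is reduced. So the section extends everywhere.

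\textbf{Step 2.} \emph{Two line bundles.} Let $\cM$ be a connected open substack of finite type, with universal source $\pi\colon Y_\cM\to\cM$ of relative dimension $d$ and universal map $\Phi$. Let $s_i\in H^0(\cX,\cL)$ exhibit $\cU$ as Mumford stable. Write $\cX=[W/\GL_N]$ with $W$ locally closed in a representation $F$. A map to $\cX$ is then determined by a vector bundle $E$ and a section $w$ of the associated vector bundle $F(E)$.

Let $\cA$ be the pullback of a very ample line bundle on the coarse space of $Y$. Choose $m$ such that $E(m)=E\otimes\cA^m$ is globally generated and has no higher cohomology, for all points of $\cM$. Set
\[
\cE=\pi_*E(m),\qquad \kappa=\det R\pi_*\big((\Phi^*\cL-\cO)\otimes(\cO-\cA^{-1})^{\otimes d}\big).
\]

\textbf{Step 3.} \emph{An open cover.} Let $\phi\colon Y_b\to\cX$ be a point of $\cM$, and pick $s=s_i$ with $\phi^*s\ne0$. Choose $d$ general sections of $\cA$, with common zero locus $P\subseteq Y$. By Bertini's theorem, $P_b$ is finite and reduced, and it lies in the smooth locus of $Y_b$ and in $\phi^{-1}(\cX_s)$. Over a neighborhood $\cS'$ of $b$, the substack $P$ is therefore finite \'etale and lies in the smooth locus of $Y\to\cS$. We take $\cS'$ to have affine coarse space, and to be the non-vanishing locus of a section of an ample line bundle on $S$.

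Let $\cM'\subseteq\cM\times_\cS\cS'$ be the open locus where $P$ maps to $\cX_s$. Over $\cS'$, the Koszul complex of $P$ gives
\[
\kappa\cong\det\pi_*(\Phi^*\cL|_P)\otimes(\det\pi_*\cO_P)^{-1}.
\]
The determinant of multiplication by $s$ is a section of this bundle, with non-vanishing locus $\cM'$.

Finitely many such $\cM'$ cover $\cM$. Multiply each of the corresponding sections by a high power of the section defining its $\cS'$. This exhibits the $\cM'$ as the non-vanishing loci of global sections of a single line bundle $\kappa\otimes\Lambda$, with $\Lambda$ pulled back from $S$. Powers of these sections descend to the coarse space $M$. They define a morphism $M\to\bP^q$ under which the $M'$ are the preimages of the standard charts. It thus suffices to prove that $(\det\cE)^{-1}$ is ample on each $M'$.

\textbf{Step 4.} \emph{The map to a Grassmannian.} Let $P_l$ be the $l$-th infinitesimal neighborhood of $P$ over $\cS'$, and let $\cJ$ be the stack of maps from fibers of $P_l\to\cS'$ to $\cX_s$. \'Etale locally on $\cS'$ it is a product of jet stacks of $\cX_s$. These are affine over $\cX_s$, since $\cX_s$ is Deligne--Mumford. So $\cJ$ is a separated Deligne--Mumford stack with affine coarse space. The spaces $H^0(P_l,E(m))$ form a vector bundle $\cW$ on $\cJ$.

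Given a family of vector bundles on fibers of $Y$, parametrized by a scheme of finite type over $\cS'$, there is an $l$ such that no nonzero section of any member vanishes on $P_l$. Indeed, the loci where this holds are open and increase with $l$. They cover the parameter scheme because the fibers of $Y$ are integral.

Write $K(E)=\ker(H^0(E(m))\otimes\cO\to E(m))$. We choose $l$ which works for the three families of bundles
\[
E(m),\qquad K(E_1)^\vee\otimes E_2(m),\qquad F(E),
\]
where the second is parametrized by $\cM'\times_{\cS'}\cM'$. The first family shows that $\cE$ is a subbundle of the pullback of $\cW$. We obtain a morphism
\[
\gamma\colon\cM'\longrightarrow\Gr_\cJ(\operatorname{rk}\cE,\cW),
\]
which pulls the Pl\"ucker bundle back to $(\det\cE)^{-1}$.

\textbf{Step 5.} \emph{The map $\gamma$ is injective on isomorphism classes of points.} Suppose that $(E_1,w_1)$ and $(E_2,w_2)$ have isomorphic images. We may assume that they have the same source. Then there is an isomorphism $\alpha$ between their restrictions to $P_l$ which identifies $H^0(E_1(m))$ with $H^0(E_2(m))$. The resulting map $K(E_1)\to E_2(m)$ vanishes on $P_l$, so it is zero. It induces a surjection $E_1\to E_2$, which is an isomorphism extending $\alpha$. Under it $w_1-w_2$ vanishes on $P_l$, so $w_1=w_2$.

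The map induced by $\gamma$ on coarse spaces is thus quasi-finite and separated. It is quasi-affine by Zariski's main theorem. A power of the Pl\"ucker bundle descends to an ample bundle on the coarse space of the Grassmannian. Hence $M'$ is a scheme on which $(\det\cE)^{-1}$ is ample.
\end{proof}

\section{Applications to moduli of fibrations}\label{S:app}

We keep the notation of the introduction, and write $G=\PGL_{N+1}$. The only further input needed is the minimizing property of the CM degree, which gives Mumford stability.

\subsection{Fibrations with arbitrary degenerate fibers}
\begin{proof}[Proof of Theorem \ref{T:fib}]
The morphism $\overline\cX\to BG$ is projective. If $\cU$ is proper, then $(\overline\cX,\cU)$ is a target, and its stable maps are the fibrations described in (1). So (1) follows from Theorem \ref{T:target}.

For (2), present $\overline\cX$ as the quotient of a quasi-affine scheme by $G\times\Gm$, and apply Theorem \ref{T:enlarge} with $X$ a point. By Remark \ref{R:BG} the resulting stack $\cB$ maps to $BG$. Let $\cZ$ be the closure of the diagonal copy of $\overline\cX$ in $\cB\times_{BG}\overline\cX$, and let $\cV\subseteq\cZ$ be the preimage of $\cB_\dm$. Then $(\cZ,\cV)$ is a target which contains $\overline\cX$ as an open substack and retracts onto it. Take the closure of the given substack in $\cK_{g,n}(\cZ,\cV)$, which is proper by Theorem \ref{T:target}. Composing the universal map with $\cZ\to\overline\cX$ extends the universal fibration.
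\end{proof}

\subsection{Moduli of Mori fiber spaces}
We recall what we need about the moduli of the fibers.
\begin{enumerate}
\item K-semistable Fano varieties, or KSBA-stable varieties, of fixed dimension $d$ and fixed volume form a stack with a projective good moduli space $\overline U$. The stack $\cU$ is separated and Deligne--Mumford, and is the preimage of an open subset $U\subseteq\overline U$. For $m$ sufficiently divisible it is locally closed in $[\Hilb/G]$. See \cite{Xu,Kol23}.
\item There is a CM line bundle $\lambda$ on $[\Hilb/G]$, and a power of it descends to an ample line bundle on $\overline U$ \cite{Xu,PX}. For a family $\pi\colon Z\to T$ over a smooth projective curve, write the rank and degree of $\pi_*\cO(k)$ for $k\gg0$ as
\[
a_0k^d+a_1k^{d-1}+\cdots\qquad\text{and}\qquad b_0k^{d+1}+b_1k^d+\cdots.
\]
Then $\deg\lambda_Z$ is a fixed positive multiple of $a_1b_0-a_0b_1$.
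\item Let $Z'\to T$ be a family of K-semistable Fano or KSBA-stable varieties with normal total space. Let $Z\to T$ be a normal polarized family isomorphic to it over $T\sm\{0\}$. Then $\deg\lambda_Z\ge\deg\lambda_{Z'}$. If $Z_0'$ is K-stable or KSBA-stable, equality holds only if the isomorphism extends over $T$. See \cite[Theorem 1.3]{Hat}, which extends results of Wang--Xu \cite{WX} and of Xu.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{T:mori}]
By Theorems \ref{T:qp} and \ref{T:main}(2), it suffices to prove that $\cU$ is Mumford stable in $\cX$. Replace $\lambda$ by a power, and choose sections $s_i$ of it on $\overline U$ whose non-vanishing loci are affine with union $U$. If each $s_i$ satisfies the hypothesis of Lemma \ref{L:extend}, then powers of the $s_i$ extend to $\cX$ with non-vanishing loci $\cU_{s_i}$, and we are done.

So let $Z\to(T,0)$ be a family in $\cX$ which lies in $\cU$ exactly over $T\sm\{0\}$. After a finite base change, its generic fiber extends to a K-semistable or KSBA-stable family $Z'$ over a projective curve. Gluing, we may assume that $T$ is projective and that $Z$ and $Z'$ agree away from $0$. Then $\lambda_Z=\lambda_{Z'}(e\cdot0)$, where $e=\deg\lambda_Z-\deg\lambda_{Z'}$.

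The normalization $\nu\colon Z^\nu\to Z$ is an isomorphism away from $Z_0$. The Hilbert polynomial of $\nu_*\cO_{Z^\nu}/\cO_Z$ has degree at most $d$. Passing to $Z^\nu$ therefore preserves $a_0$, $a_1$ and $b_0$, and adds the coefficient of $k^d$ in this polynomial to $b_1$. Hence $\deg\lambda_Z\ge\deg\lambda_{Z^\nu}$, with equality only if $\nu$ is an isomorphism in codimension one. Since $Z_0$ has no embedded points, $Z$ is $S_2$, so equality forces $Z=Z^\nu$.

Together with (3) this gives $e\ge0$. If $Z'_0\in\cU$ it gives $e>0$, because $Z_0\notin\cU$. Now $s_i$ is a regular section of $\lambda_{Z'}$, and it vanishes at $0$ if $Z_0'\notin\cU$. In both cases it has a zero at $0$ as a section of $\lambda_Z$.
\end{proof}

\end{document}
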